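# The local system of derived categories over the GKZ moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Gorenstein affine toric variety we construct a local system of categories on the whole complement of the principal $A$-determinant. Its fibres near the large radius limits are the derived categories of the projective stacky toric crepant resolutions. Large radius loops act by line bundles, and wall-crossing paths act by window equivalences. On $K$-theory, transport along every path is analytic continuation of solutions of the better-behaved GKZ system. This proves the toric monodromy conjecture of homological mirror symmetry. It also gives the corresponding action on the derived categories of Batyrev–Borisov Calabi–Yau complete intersections.

## 1. Introduction

### Setting

Let $N$ be a lattice of rank $d\ge2$ with dual $M$. Let $v_1,\dots,v_n\in N$ be distinct vectors spanning $N_{\mathbb R}$, on which some $\deg\in M$ takes the value $1$. They generate a cone $C$ over a polytope $\Delta$. Put $X_0=\operatorname{Spec}\mathbb C[C^\vee\cap M]$, $\mathbb T=N\otimes\mathbb C^*$ and $\mathbb T^\vee=\operatorname{Hom}(N,\mathbb C^*)$.

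Let $B\subset\mathbb C^n$ be the set of $x$ such that
$$\sum_{v_j\in\Gamma}x_jz^{v_j}v_j\neq0\quad\text{for every nonzero face $\Gamma$ of $C$ and every }z\in\mathbb T^\vee .$$
This is the complement of the principal $A$-determinant [GKZ]. The orbifold $\mathcal M=[B/\mathbb T^\vee]$ is called the Fayet–Iliopoulos parameter space, or the stringy Kähler moduli space.

A regular triangulation $\Sigma$ with vertices among the $v_j$ gives a smooth toric Deligne–Mumford stack $X_\Sigma$, crepant over $X_0$. It is open in $[\mathbb C^n/\mathsf G]$, where $\mathsf G=\ker((\mathbb C^*)^n\to\mathbb T)$. It carries line bundles $\mathcal O(m)=\mathcal O(\sum m_jD_j)$ for $m\in\mathbb Z^n$.

For $p\in C$, let $b^\Sigma(p)\in\mathbb R^n_{\ge0}$ be the coordinates of $p$ in the cone of $\Sigma$ containing it. The secondary cone $C_\Sigma$ consists of the $\psi\in\mathbb R^n$ such that, for all $p$, the point $b^\Sigma(p)$ minimizes $\psi$ on the polytope
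$$\Pi_p=\{a\in\mathbb R^n_{\ge0}:\textstyle\sum a_jv_j=p\}.$$
Fix an interior point $\psi_\Sigma\in C_\Sigma$ and $\lambda\gg0$. The *large radius region* is $B_\Sigma=\{x:-\log|x|\in\lambda\psi_\Sigma+C_\Sigma\}$.

Suppose $C_{\Sigma_-}$ and $C_{\Sigma_+}$ share a wall. The wall spans $h^\perp$, where $\sum h_jv_j=0$ is a primitive integral relation with $h\ge0$ on $C_{\Sigma_+}$. Put $I_\pm=\{j:\pm h_j>0\}$ and $\nu=\sum_{I_+}h_j=\sum_{I_-}|h_j|$. A *wall-crossing path* runs from $B_{\Sigma_-}$ to $B_{\Sigma_+}$ with constant argument $\alpha\in\mathbb R^n$ and satisfies
$$\langle h,\alpha\rangle\notin\pi\nu+2\pi\mathbb Z,\qquad-\log|x|\in\lambda\psi_0+(C_{\Sigma_-}\cup C_{\Sigma_+}).$$
Here $\psi_0$ is in the relative interior of the wall, and $\lambda$ is large depending on $\langle h,\alpha\rangle$. Let $f_\pm:\hat X\to X_{\Sigma_\pm}$ be the common weighted blow-up defined by the vector $\sum_{I_+}h_jv_j$.

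### The problem and previous results

Kontsevich's homological mirror symmetry predicts that the categories $D^b(X_\Sigma)$ are fibres of one local system on $\mathcal M$, whose Grothendieck groups form the better-behaved GKZ system [BH2, H1]. In particular $\pi_1(\mathcal M)$ should act on $D^b(X_\Sigma)$. Barbieri, Hanlon and Hicks [BHH] call this the toric HMS monodromy conjecture and record it as open in 2026. The best previous results are the following.

- Halpern-Leistner and Sam [HLS] constructed the local system in the *quasi-symmetric* case, where the discriminant is a hyperplane arrangement in logarithmic coordinates. Špenko and Van den Bergh [SV1] related it to GKZ systems.
- Special families were treated in [ST, DS, Ki, BHH].
- Špenko and Van den Bergh [SV2] obtained an action on the derived category of the toric *boundary divisor* of $X_\Sigma$.
- Borisov–Horja [BH1] and Han [H1] proved that analytic continuation across a single wall agrees with the Fourier–Mukai transform on $K$-theory.

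### Results

We make no assumption on the $v_j$ beyond those above.

**Theorem A.** *There is a locally constant sheaf of $\mathbb C$-linear stable $\infty$-categories on $\mathcal M$. Its fibre at $x\in B_\Sigma$ is identified with $D^b(X_\Sigma)$ by a choice of $\alpha=\arg x\in\mathbb R^n$, locally constantly in $(x,\alpha)$. Its transport functors $\Psi_\gamma$ satisfy:*

1. *The loop in $B_\Sigma$ that moves $\alpha$ to $\alpha+2\pi m$ acts by $\otimes\,\mathcal O(-m)$.*
2. *A wall-crossing path acts by the window equivalence that fixes the $\mathcal O(m)$ with $|\langle h,\alpha-2\pi m\rangle|<\pi\nu$. For $\pi\nu-2\pi<\langle h,\alpha\rangle<\pi\nu$, the range used in [H1], this is the Fourier–Mukai functor $f_{+*}f_-^*$.*

Let $\Gamma_\Sigma$ and $\Gamma^\circ_\Sigma$ be the Gamma series solutions of $\mathrm{bbGKZ}(C,0)$ and $\mathrm{bbGKZ}(C^\circ,0)$ [BH2, H1]. They take values in $K_0(X_\Sigma)_{\mathbb C}$ and $K_0^c(X_\Sigma)_{\mathbb C}$ respectively. The map $Z_\Sigma(E)=\chi(E,\Gamma^\circ_\Sigma)$ identifies $K_0(X_\Sigma)_{\mathbb C}$ with the solution space of the second system.

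**Theorem B.** *Let $\gamma$ be any path in $B$ between positive real points of $B_\Sigma$ and $B_{\Sigma'}$. For every $E\in D^b(X_\Sigma)$, the analytic continuation of $Z_\Sigma(E)$ along $\gamma$ is $Z_{\Sigma'}(\Psi_\gamma E)$. Moreover $\Psi_\gamma$ carries the continuation of $\Gamma_\Sigma$ to $\Gamma_{\Sigma'}$.*

Now fix a cocharacter $\mathbb G_m\to\mathbb T$ and a function $s\ne0$ on $X_0$ of weight one. Let $S_\Sigma\subset X_\Sigma$ be its zero locus. The category of graded matrix factorizations is $\mathrm{MF}(X_\Sigma,s)=D^b([S_\Sigma/\mathbb G_m])/\mathrm{Perf}$.

**Theorem C.** *There is a local system of categories on $B$ with fibre $\mathrm{MF}(X_\Sigma,s)$ over $B_\Sigma$. Large radius loops and wall-crossing paths act by the functors induced by line bundles and windows as in Theorem A.*

*In particular, let $Y$ be a Calabi–Yau complete intersection given by a nef partition of a projective toric orbifold. Then $\pi_1(B)$ acts in this way on $D^b(Y)$, where $B$ is the space of nondegenerate coefficients of the Batyrev–Borisov mirror.*

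We do not address faithfulness of these actions, or their extension across the discriminant.

### The idea

The group $\pi_1(\mathcal M)$ is not known in general, and we never compute it. Put $V=M_{\mathbb R}$ and $T=V/2\pi M$. We use an $x$-dependent moment map to identify $\mathbb T^\vee$ with $T\times C^\circ\subset T^*T$. The polynomial $\sum x_jz^{v_j}$ becomes a Lipschitz function $W_x$ on $T\times C$, homogeneous of degree one. The fibre at $x$ consists of the compact objects of
$$\{F\in\mathrm{Sh}(T):\ W_x\text{ is real and positive at every nonzero covector of }SS(F)\}.$$

Nondegeneracy of $x$ says that the Poisson bracket of $\operatorname{Re}W_x$ and $\operatorname{Im}W_x$ is positive. The flow of $\operatorname{Im}W_x$ then contracts every sheaf microsupported in $\{\operatorname{Re}W_x>0\}$ to an object of this category. This is an open condition on $W_x$, which gives local constancy. The functions $W_x$ also have uniform tropical limits, where the category is exactly that of the coherent–constructible correspondence.

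The expectation that such a family should come from the mirror is standard. Our flow is modelled on Giroux's open books. Its use on sheaves is inspired by gapped specialization [NS] and wrapping functors [Kuo]. The window in Theorem A is the grade restriction rule of [HHP, Se].

## 2. Symbols

Write $(\theta,p)\in T\times N_{\mathbb R}=T^*T$ and $r=\langle\deg,p\rangle$. The letter $K$ denotes constants.

Let $x\in\mathbb C^n$ have $x_j\neq0$ whenever $v_j$ is a vertex of $\Delta$. The moment map $y\mapsto\sum|x_j|e^{\langle y,v_j\rangle}v_j$ is a diffeomorphism $V\to C^\circ$ [Fu, §4.2]. Let $y(x,p)$ be its inverse, and put $w_j(p)=x_je^{\langle y(x,p),v_j\rangle}$. These functions are homogeneous of degree one, and
$$\sum|w_j(p)|\,v_j=p,\qquad\sum|w_j(p)|=r.\tag{1}$$
We call $w=(w_j)$ the *symbol* of $x$. To it we attach
$$e_j(\theta,p)=w_j(p)e^{i\langle\theta,v_j\rangle},\qquad W=\sum e_j .$$
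Thus $W=\sum x_jz^{v_j}$ at $z=e^{y+i\theta}$.

Put $Q=\sum|w_j|\,v_j\otimes v_j:V\to N_{\mathbb R}$. Derivatives in $p$ satisfy
$$\partial_vw_k=w_k\langle Q^{-1}v_k,v\rangle,\qquad|w_k|\,|Q^{-1}v_k|\le K,\tag{2}$$
with $K$ independent of $x$ and $p$. The bound is a classical fact about weighted least squares (cf. [St]). By the Cramer and Cauchy–Binet formulas, $Q^{-1}\sum|w_j|c_jv_j$ is a convex combination of the solutions $u$ of the systems $\langle u,v_j\rangle=c_j$ $(j\in J)$, where $(v_j)_{j\in J}$ runs over bases.

So symbols are uniformly Lipschitz and extend to $C$. Let $\mathcal S$ be their closure in the norm $\|w\|=\sup_\Delta\sum|w_j|$. We call all elements of $\mathcal S$ symbols. They satisfy (1), so $w_j$ vanishes on each face not containing $v_j$.

The symbol is locally Lipschitz in $x$. This follows from (2), the formula $\partial y/\partial|x_j|=-e^{\langle y,v_j\rangle}Q^{-1}v_j$, and the bound $e^{\langle y,v_j\rangle}\le\max_{v_k\text{ vertex}}|x_k|^{-1}$ on $\Delta$.

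For a complex function $W$ on $T^*T$ put $[W]=\operatorname{Im}\langle\partial_\theta W,\overline{\partial_pW}\rangle$. This is the Poisson bracket of its real and imaginary parts. Fix a large $K_0$ and define, for $e\in\mathbb C^n$,
$$\beta(e)=\max_{u\in M_{\mathbb C},\,|u|\le K_0}\Big(2\operatorname{Re}\sum e_j\overline{\langle u,v_j\rangle}-\sum|e_j|\,|\langle u,v_j\rangle|^2\Big).$$
This function is Lipschitz, and it is positive exactly when $\sum e_jv_j\ne0$. It is at most $\sum|e_j|$, with equality when the $v_j$ with $e_j\neq0$ are linearly independent.

**Lemma 2.1.** *For $w\in\mathcal S$ and almost every $p$,*
$$|w_j\,\partial_{v_j}w_k|\le K|w_k|,\qquad[W]=\operatorname{Re}\sum_{j,k}e_j\overline{\partial_{v_j}e_k}=\beta(e).$$

*Proof.* For the symbol of a point $x$, the inequality follows from (2). Also $[W]=\langle Q^{-1}\xi,\bar\xi\rangle$ with $\xi=\sum e_jv_j$. This is the unconstrained maximum in the definition of $\beta$. It is attained at $u=Q^{-1}\xi$, which is bounded by (2). Both statements pass to uniform limits, because the derivatives then converge weak-$*$ in $L^\infty$. ∎

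Define $\mu(w)\in[0,1]$ by $\mu(w)^2=\min_{T\times\Delta}\beta(e)$. This is continuous on $\mathcal S$. Let $\mathcal S^{\rm nd}$ be the open set where $\mu>0$.

The symbol of $x$ lies in $\mathcal S^{\rm nd}$ if and only if $x\in B$. Indeed, let $y$ tend to infinity along an outer normal of a face $\Gamma$. This shows that the vectors $e(\theta,p)$ with $p$ in the relative interior of $\Gamma$ are exactly the truncations $(x_jz^{v_j})_{v_j\in\Gamma}$.

Define the *tropical symbols* by $w_j^{\Sigma,\alpha}=e^{i\alpha_j}b_j^\Sigma$.

**Lemma 2.2.** *As $\lambda\to\infty$, the symbols of points $x\in B_\Sigma$ approach $w^{\Sigma,\arg x}$ uniformly. We have $\mu(w^{\Sigma,\alpha})=1$, so $B_\Sigma\subset B$ for large $\lambda$. Wall-crossing paths also lie in $B$.*

*Proof.* Let $\psi=-\log|x|$ and $p\in\Delta$. By Lagrange multipliers, $|w(p)|$ minimizes $\langle\psi,a\rangle+\sum a_j\log a_j$ on $\Pi_p$. The second term lies in $[-\log n,0]$. So if $\psi_0\in C_\Sigma$ and $\psi\in\lambda\psi_0+C_\Sigma$, then
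$$0\le\langle\psi_0,|w(p)|-b^\Sigma(p)\rangle\le(\log n)/\lambda.\tag{3}$$
For $\psi_0$ in the interior of $C_\Sigma$, the minimizer $b^\Sigma(p)$ is unique. Compactness then gives the uniform convergence. The support of $b^\Sigma(p)$ is linearly independent, so $\mu=1$.

Now let $\psi_0$ be in the relative interior of the wall, and fix the value of $\langle h,\alpha\rangle$. Suppose degenerate points occur for arbitrarily large $\lambda$. By (3) and compactness, there is $e\ne0$ such that $\sum e_jv_j=0$ and $|e|$ minimizes $\psi_0$ on some $\Pi_p$. Moreover $e_j=|e_j|e^{i\alpha'_j}$ with $\langle h,\alpha'\rangle\equiv\langle h,\alpha\rangle \pmod{2\pi}$.

The point $|e|$ minimizes every $\psi$ in the wall. The points $|e|\pm\epsilon\operatorname{Re}e$ and $|e|\pm\epsilon\operatorname{Im}e$ lie in $\Pi_p$. Hence $e$ is orthogonal to the wall, so $e\in\mathbb C^*h$. This forces $\langle h,\alpha\rangle\equiv\pi\nu$, a contradiction. ∎

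Symbols are not smooth, so we approximate them.

**Lemma 2.3.** *Let $s\mapsto w(s)\in\mathcal S$ be Lipschitz near a closed ball $\bar U$, possibly a point. For small $\eta>0$ there are functions $w_j^\eta(s,p)$, homogeneous of degree one in $p$ and smooth in $(\eta,s,p)$ for $(s,p)$ near $\bar U\times(C\setminus0)$, such that on $C$:*

*(a) $w^\eta-w=O(\eta r)$, and $\partial_\eta w^\eta$ and $\partial_sw^\eta$ are $O(r)$;*

*(b) $w_j^\eta$ vanishes near $\Gamma\setminus 0$ for each face $\Gamma$ not containing $v_j$;*

*(c) $[W^\eta]=\beta(e)+O(\eta r)$.*

*Proof.* Choose a smooth cutoff $\vartheta$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\hat w_k=\vartheta(|w_k|/\eta r)\,w_k$. Near $r=1$ this is uniformly Lipschitz in $(\eta,s,p)$. It differs from $w_k$ only where $|w_k|\le2\eta r$, so Lemma 2.1 gives
$$w_j\,\partial_{v_j}(\hat w_k-w_k)=O(\eta r).\tag{4}$$

Let $w^\eta(s,p)$ be the average of $\hat w(s+\eta s',p+\eta r(p)q)$ against a fixed smooth probability density in $(s',q)$. Take its support compact and sufficiently close to the origin, with $q\in C^\circ$. Then (a) and (b) follow from the Lipschitz bounds.

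For (c), the bracket is $\operatorname{Re}\sum e_j^\eta\overline{\partial_{v_j}e_k^\eta}$. Differentiate under the average, and replace $e_j^\eta$ by the value of $e_j$ at the point being averaged. The error is $O(\eta r)$. Now apply (4), Lemma 2.1 and the Lipschitz property of $\beta$. ∎

## 3. The categories

Sheaves take values in unbounded complexes of $\mathbb C$-vector spaces, and all functors are derived. We write $\dot{SS}$ for the microsupport minus the zero section. We use the following standard facts; see [RS, Kuo] for the unbounded setting.

**(F1)** The estimates of [KS, §5.4] hold for proper direct images, non-characteristic inverse images, $\otimes$ and $\mathcal Hom$. Sheaves microsupported in a given closed conic set are closed under limits and colimits, and their inclusion has a left adjoint.

**(F2)** (Microlocal Morse lemma.) Let $q$ be the projection along a real coordinate $t$, with dual coordinate $\tau$. If $\tau\le0$ on $SS(F)$, then $q_!(F_{\{a<t\le b\}})=0$.

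**(F3)** [GKS, Theorem 3.7 and Remark 3.9] Let $\phi_{s,t}$ be a smooth family, over a ball of parameters $s$, of homogeneous Hamiltonian isotopies of $T^*T\setminus0$. Every $F\in\mathrm{Sh}(T)$ extends functorially to a sheaf $\tilde F$ in the variables $(s,t,\theta)$ that equals $F$ at $t=0$. The set $\dot{SS}(\tilde F)$ consists of the points with $(\theta,p)\in\phi_{s,t}(\dot{SS}F)$ whose covector dual to $(s,t)$ is
$$(\zeta,\tau)=-\langle p,\partial\theta/\partial(s,t)\rangle.$$

Let $U$ be a manifold and $\mathrm{pr}:U\times T\to U$ the projection. Call a sheaf on $U\times T$ *non-characteristic* if $p\ne0$ on its $\dot{SS}$.

**Lemma 3.1.** *Let $F,G$ be non-characteristic, and suppose that no triple $(s,\theta,p)$ occurs in both $\dot{SS}(F)$ and $\dot{SS}(G)$. Then $\mathrm{pr}_*\mathcal Hom(F,G)$ is locally constant, with stalks $\operatorname{Hom}(F_s,G_s)$.*

*Proof.* By [KS, 5.4.14], $SS\,\mathcal Hom(F,G)\subset SS(G)-SS(F)$. This set meets $\{p=0\}$ only in the zero section. So the proper direct image is microsupported in the zero section, and is locally constant.

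Let $\iota$ be the inclusion of the fibre over $s$. The costalk at $s$ is $\operatorname{Hom}(\iota^*F,\iota^!G)$, and $\iota^!G=\iota^*G[-\dim U]$ by [KS, 5.4.13]. This identifies the stalk. ∎

**Definition.** For a locally Lipschitz family $w:U\to\mathcal S^{\rm nd}$, put
$$\mathcal D(U)=\{F\in\mathrm{Sh}(U\times T):\ p\in C\text{ and }W_s(\theta,p)\in\mathbb R_{>0}\text{ on }\dot{SS}(F)\}.$$
The condition is local on $U$, so $\mathcal D$ is a sheaf of stable $\infty$-categories. Its objects are non-characteristic, since $W=0$ at $p=0$. For a single symbol we write $\mathcal D_w$.

Let $\mathsf T_a$ be direct image under $\theta\mapsto\theta+a\deg$. This translation multiplies $W$ by $e^{ia}$.

**Lemma 3.2.** *For $F,G\in\mathcal D(U)$, a natural map $G\to\mathsf T_\pi G$ induces*
$$\mathrm{pr}_*\mathcal Hom(F,G)\simeq\mathrm{pr}_*\mathcal Hom(F,\mathsf T_\pi G).$$
*If $U$ is a ball, each restriction $\mathcal D(U)\to\mathcal D_{w(s)}$ is fully faithful.*

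*Proof.* Let $G^\sharp$ be the sheaf on $U\times T\times\mathbb R$ with slices $\mathsf T_tG$. On its microsupport $\tau=-r\le0$. By (F2), $G\simeq q_*(G^\sharp_{[0,\pi]})$. Restriction to $t=\pi$ defines the map, compatibly with restriction in $U$.

Since $G^\sharp$ is non-characteristic, $G^\sharp_{[0,\pi]}$ is the direct image of its restriction to $0<t<\pi$. On $\dot{SS}(\mathsf T_tG)$ the argument of $W$ is $t$. So Lemma 3.1 applies to $q^*F$ and $G^\sharp$ over $U\times(0,2\pi)$. The sections over $(0,\pi)$ of the resulting locally constant sheaf agree with its restriction to $t=\pi$. This is the first claim.

The second claim follows from Lemma 3.1 for $F$ and $\mathsf T_\pi G$. ∎

## 4. Contraction and local constancy

Call $F\in\mathrm{Sh}(T)$ *$w$-positive* if $p\in C$ and $\operatorname{Re}W>0$ on $\dot{SS}(F)$. By compactness, then $\operatorname{Re}W>\delta r$ there for some $\delta>0$. An inequality such as $W\ge\mu r$ includes the assertion that $W$ is real.

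The following is the main step.

**Proposition 4.1.** *Let $w$ be a Lipschitz family of symbols near a closed ball $\bar U$, possibly a point, and let $0<\delta<\mu=\min_{\bar U}\mu(w(s))$. Let $F\in\mathrm{Sh}(T)$ satisfy $p\in C$ and $\operatorname{Re}W_s>\delta r$ on $\dot{SS}(F)$ for all $s\in\bar U$. Then there is $F_\infty\in\mathcal D(U)$ such that:*

*(a) $W_s\ge\mu r$ and $|\zeta|\le Kr$ on $SS(F_\infty)$;*

*(b) $\operatorname{Hom}(F_\infty|_s,\mathsf T_\pi G)\simeq\operatorname{Hom}(F,\mathsf T_\pi G)$ for all $s\in U$ and all $w(s)$-positive $G$.*

*The isomorphism is natural in $G$. The construction is natural in $F$ as long as $SS(F)$ stays in a fixed closed conic set satisfying the hypothesis.*

*Proof.* **The flow.** Put $\eta=\eta_0e^{-t}$ and $H=\operatorname{Im}W_s^\eta$. Extend $H$ to $T^*T\setminus0$ by a homogeneous cutoff outside $T\times C$. Consider
$$\dot\theta=-\partial_pH,\qquad\dot p=\partial_\theta H=\sum\operatorname{Re}(e^\eta_j)\,v_j .$$
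The flow exists for all $t>-1$, since the cosphere bundle is compact. By Lemma 2.3(b), the linear function defining a facet of $C$ is conserved near that facet. So the flow preserves $T\times C$ and $T\times C^\circ$. Let $\tilde F$ be given by (F3).

Write $W^\eta_s/r=g_1+ig_2$. Along a trajectory we have $\dot r=g_1r$, $\tau=H$ and $\dot\zeta=\partial_sH$. The derivative of $\operatorname{Re}W^\eta_s$ is $[W^\eta_s]$ plus its explicit time derivative, which is $O(\eta r)$. Lemma 2.3 therefore gives
$$\dot g_1\ge\mu^2-g_1^2-K\eta,\qquad\dot g_2=-g_1g_2+O(\eta),\qquad\frac d{dt}\frac\zeta r=-g_1\frac\zeta r+O(1).\tag{5}$$

Choose $\delta'\in(\delta,\mu)$ with $\operatorname{Re}W_s>\delta'r$ on $\dot{SS}(F)$, and take $\eta_0$ small. By (5), the following hold uniformly on trajectories starting in $\dot{SS}(F)$:

- $g_1\ge\delta'$ and $\operatorname{Re}W_s>\delta r$ for all $t\ge0$, and also for $t$ slightly negative;
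- $\liminf_{t\to\infty}g_1\ge\mu$;
- $|\tau|/r=|g_2|\le\epsilon(t):=Ke^{-\delta t/2}$;
- $|\zeta|/r$ is bounded.

**The limit.** Take $t_0$ large. Choose a uniformly small smooth function $c(t)$, equal to $0$ for $t\le t_0-1$ and to $-\int_t^\infty\epsilon$ for $t\ge t_0$. Translate the slice of $\tilde F$ at time $t$ by $\mathsf T_{c(t)}$, and call the result $\tilde F'$.

This keeps $\operatorname{Re}W_s>0$ on $\dot{SS}$. It replaces $\tau$ by $\tau-c'(t)r$, which is $\le0$ for $t\ge t_0$. By (F2), the sheaf
$$F_\infty=q_!\big(\tilde F'_{\{t>t_1\}}\big)[1]$$
does not depend on $t_1>t_0$.

The sheaf $F_\infty$ is the colimit, as $t_2\to\infty$, of the proper direct images of $\tilde F'_{\{t_1<t<t_2\}}[1]$. These cutoffs are non-characteristic and alter only the $\tau$-component of the microsupport. So $SS(F_\infty)$ lies in the closure of the projection of $SS(\tilde F')\cap\{t\ge t_1\}$ to $T^*(U\times T)$. Letting $t_1\to\infty$ proves (a), and hence $F_\infty\in\mathcal D(U)$.

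By base change and adjunction, $\operatorname{Hom}(F_\infty|_s,\mathsf T_\pi G)$ is the complex of morphisms from $\tilde F'|_s$ to $q^*\mathsf T_\pi G$ over $\{t>t_1\}$. We have $\operatorname{Re}W_s>0$ on $\dot{SS}(\tilde F'|_s)$ and $\operatorname{Re}W_s<0$ on $\dot{SS}(\mathsf T_\pi G)$. Lemma 3.1, with parameter $t$, identifies this complex with its value at $t=0$. This proves (b). ∎

**Corollary 4.2.** *For $w\in\mathcal S^{\rm nd}$, the category $\mathcal D_w$ consists of all sheaves microsupported in the closed set $\{W\ge\mu(w)r\}$.*

*Proof.* Let $F\in\mathcal D_w$. By (b) and Lemma 3.2, $F$ and $F_\infty$ corepresent the same functor on $\mathcal D_w$. So $F\simeq F_\infty$, and (a) applies. The other inclusion is clear. ∎

The inclusion of $\mathcal D_w$ in $\mathrm{Sh}(T)$ therefore has a left adjoint $\ell_w$. Put
$$R_w=\ell_w\circ\mathsf T_{-\pi}:\mathrm{Sh}(T)\to\mathcal D_w.$$
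By Lemma 3.2, $R_w\simeq\mathrm{id}$ on $\mathcal D_w$. If $F$ is $w$-positive, then $R_wF\simeq F_\infty$ by (b). By Lemma 3.1, the object $R_wF$ is unchanged if we first move $F$ for a finite time by the flow above.

Call an open set in $\mathcal S^{\rm nd}$ *small* if $\|w-w'\|<\mu(w)$ for all $w,w'$ in it. Every point has a small neighbourhood. For $w,w'$ in a small set, all objects of $\mathcal D_w$ are $w'$-positive by Corollary 4.2.

**Proposition 4.3.** *For a continuous path $\gamma$ in $\mathcal S^{\rm nd}$ with a fine subdivision $w_0,\dots,w_l$, the functor*
$$\Psi_\gamma=R_{w_l}\cdots R_{w_1}:\mathcal D_{w_0}\to\mathcal D_{w_l}$$
*is an equivalence. Up to isomorphism it depends only on the homotopy class of $\gamma$. It restricts to the identity on local systems on $T$. If $F$ is positive for all symbols on $\gamma$, then*
$$\Psi_\gamma R_{w_0}F\simeq R_{w_l}F.\tag{6}$$

*Proof.* Let $w',w''$ lie in a small set, let $F$ be $w'$-positive, and let $G\in\mathcal D_{w''}$. Then $G$ is $w'$-positive. Proposition 4.1(b) gives
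$$\operatorname{Hom}(R_{w''}R_{w'}F,G)=\operatorname{Hom}(R_{w'}F,\mathsf T_\pi G)\simeq\operatorname{Hom}(F,\mathsf T_\pi G)=\operatorname{Hom}(R_{w''}F,G).$$
This proves (6).

It also gives $R_{w''}R_{w'}\simeq R_{w''}$ as functors on $\mathcal D_w$, for any $w$ in the same small set. Taking $w''=w$, and then exchanging $w$ and $w'$, shows that $R_{w'}:\mathcal D_w\to\mathcal D_{w'}$ is an equivalence. The same relation gives invariance under refinement and, by subdividing a square, under homotopy. Finally, local systems belong to every $\mathcal D_w$. ∎

**Theorem 4.4.** *For every locally Lipschitz family in $\mathcal S^{\rm nd}$, the sheaf of categories $\mathcal D$ is locally constant. Its stalks are the $\mathcal D_w$, and its transport functors are the $\Psi_\gamma$.*

*Proof.* Work in an open set of parameters on which $\mu>3\delta$ and any two symbols differ by less than $\delta$. Let $U$ be a ball with closure in this set, and let $s\in U$.

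Restriction $\mathcal D(U)\to\mathcal D_{w(s)}$ is fully faithful by Lemma 3.2. By Corollary 4.2, each $F\in\mathcal D_{w(s)}$ satisfies the hypothesis of Proposition 4.1. The resulting $F_\infty\in\mathcal D(U)$ restricts to $R_{w(s)}F\simeq F$. So restriction is an equivalence for all such $U$ and $s$, which is local constancy.

For $F\in\mathcal D(U)$, $s'\in U$ and $G\in\mathcal D_{w(s')}$, Lemmas 3.1 and 3.2 give
$$\operatorname{Hom}(F_s,\mathsf T_\pi G)\simeq\operatorname{Hom}(F_{s'},\mathsf T_\pi G)\simeq\operatorname{Hom}(F_{s'},G).$$
So $F_{s'}\simeq R_{w(s')}F_s$, naturally in $F$. ∎

Apply this to $B$. An element $z\in\mathbb T^\vee$ acts on $B\times T$ by $(x,\theta)\mapsto((z^{v_j}x_j),\theta-\arg z)$. This preserves $W$ and the fibrewise covector $p$, even when $z$ varies with the parameter. So $\mathcal D$ descends to a locally constant sheaf on $\mathcal M$. **The local system of Theorem A consists of its fibrewise compact objects.**

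## 5. Large radius limits and walls

### The tropical fibres

At $w^{\Sigma,0}$ we have $\mu=1$ and $W=\sum b_j^\Sigma(p)e^{i\langle\theta,v_j\rangle}$. By Corollary 4.2, the fibre consists of the sheaves microsupported in
$$\{W\ge r\}=\Lambda_\Sigma:=\{(\theta,p):p\in C,\ e^{i\langle\theta,v_j\rangle}=1\text{ whenever }b^\Sigma_j(p)>0\}.$$
This is the Fang–Liu–Treumann–Zaslow skeleton.

Let $\varpi:V\to T$ be the covering. For a cone of $\Sigma$ with index set $J$, put
$$V_J(\alpha)=\{\theta\in V:\langle\theta,v_j\rangle+\alpha_j<0\text{ for }j\in J\}.$$
Let $\tilde P_\Sigma(\alpha)$ be the Čech complex, for the cover by maximal cones, with terms $\mathbb C_{V_J(\alpha)}[d]$. Put $P_\Sigma(\alpha)=\varpi_!\tilde P_\Sigma(\alpha)$. We use the following theorem, with the coordinate on $V$ rescaled by $-2\pi$.

**Coherent–constructible correspondence** [FLTZ, Kuw]. *There is an equivalence $\kappa_\Sigma:\mathrm{QCoh}(X_\Sigma)\to\mathrm{Sh}_{\Lambda_\Sigma}(T)$. It takes the Čech resolution of $\mathcal O(m)$ to $P_\Sigma(-2\pi m)$, functorially in $m\in(\mathbb Z^n,\le)$. It takes direct images from the open torus to the local systems.*

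In particular the compact objects form $D^b(X_\Sigma)$.

Given $x\in B_\Sigma$ and $\alpha=\arg x$, follow the path $xe^{-t\psi_\Sigma}$, $0\le t\le\infty$. By Lemma 2.2 it is a continuous path in $\mathcal S^{\rm nd}$ ending at $w^{\Sigma,\alpha}$. Then move $\alpha$ to $0$ in $\mathbb R^n$. Transport along this path, followed by $\kappa_\Sigma^{-1}$, is the identification in Theorem A. It is locally constant in $(x,\alpha)$ by homotopy invariance.

Let $V_-=\{\theta:\langle\theta,v_j\rangle<0\text{ for all }j\}$, and put $\mathcal P=\varpi_!\mathbb C_{V_-}[d]$.

**Lemma 5.1.** *(a) Transport from $w^{\Sigma,0}$ to $w^{\Sigma,\alpha}$ takes $\kappa_\Sigma\mathcal O(m)$ to $P_\Sigma(\alpha-2\pi m)$.*

*(b) $\kappa_\Sigma\mathcal O=P_\Sigma(0)\simeq\mathcal P$ for every $\Sigma$.*

*(c) $\mathcal P$ is positive for every symbol with $w_j=|w_j|e^{i\alpha_j}$ and all $|\alpha_j|<\pi/2$.*

*Proof.* (a) As $\alpha$ varies, the $P_\Sigma(\alpha)$ form a sheaf on $\mathbb R^n\times T$. Its covectors have the form $\sum_{j\in J}c_j\,d(\langle\theta,v_j\rangle+\alpha_j)$ with $c_j\ge0$, where $c_j>0$ only if $\langle\theta,v_j\rangle+\alpha_j\in2\pi\mathbb Z$. At such a covector $W=r=\sum c_j$. So this sheaf is a section of $\mathcal D$, and Theorem 4.4 applies.

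(b) The maximal simplices give a closed convex cover of the convex set $\Delta\cap\{\theta\ge0\}$. The stalk of $\tilde P_\Sigma(0)[-d]$ at $\theta$ is the cochain complex of a full simplex relative to the nerve of this cover. It is $\mathbb C$ when the set is empty, that is, when $\theta\in V_-$. Otherwise it vanishes. So the natural map $\mathbb C_{V_-}[d]\to\tilde P_\Sigma(0)$ is an isomorphism.

(c) On $SS(\mathcal P)$ we have $p\in C$, and $e^{i\langle\theta,v_j\rangle}=1$ for all $v_j$ in the smallest face containing $p$. So $W=\sum w_j(p)$ there. ∎

### Recognizing a functor

Let $\jmath$ denote the inclusion of the open torus. Each $\Psi_\gamma$ between tropical fibres is the identity on local systems. Passing to left adjoints gives $\jmath^*\Psi_\gamma\simeq\jmath^*$.

**Lemma 5.2.** *Let $(X,X',\mathcal W)$ be either $(X_\Sigma,X_\Sigma,\mathbb Z^n)$ or*
$$(X_{\Sigma_-},\ X_{\Sigma_+},\ \{m:k\le\langle h,m\rangle<k+\nu\}).$$
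*Let $\Psi:\mathrm{QCoh}(X)\to\mathrm{QCoh}(X')$ be a $\mathbb C$-linear equivalence with $\jmath^*\Psi\simeq\jmath^*$ and $\Psi\mathcal O(m)\simeq\mathcal O(m)$ for $m\in\mathcal W$. Then $\Psi$ is the identity in the first case and the window equivalence in the second.*

*Proof.* Let $\mathcal A$ be the linear category of the line bundles $\mathcal O(m)$, $m\in\mathcal W$, on $[\mathbb C^n/\mathsf G]$. We first recall why $\mathrm{QCoh}(X)$ is a localization of the derived category of $\mathcal A$-modules. In the first case this is restriction to an open substack.

In the second case, $X$ is open in the complement $X^\flat$ of the subspace where the coordinates indexed by $I_-$ vanish. Local cohomology along that subspace has $h$-weights at least $\nu$. So $\mathcal A$ embeds fully faithfully in $\mathrm{QCoh}(X^\flat)$, with no higher Ext groups. The Koszul complex of those coordinates shows that it generates. This is the usual window argument [Se].

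A colimit-preserving functor on $\mathrm{QCoh}(X)$ is therefore determined by its restriction to $\mathcal A$. The identity and the window equivalence restrict to the tautological functor. Line bundles have no negative Ext groups, so it is enough to show that $\Psi$ does so on ordinary morphisms.

Restriction to the torus embeds $\operatorname{Hom}^0_X(\mathcal O(m),\mathcal O(m'))$ in $\mathbb C[M]$. The image is spanned by the $u\in M$ for which $l_j=\langle u,v_j\rangle+m'_j-m_j\ge0$ at all rays $j$ of the fan.

This image is the same for $X'$. Indeed, the rays differ only if one of $I_\pm$ is a singleton $\{j_0\}$, and then only by $j_0$. In that case the other inequalities and $|\langle h,l\rangle|<\nu$ imply $\nu l_{j_0}>-\nu$, so $l_{j_0}\ge0$.

Choose isomorphisms $\Psi\mathcal O(m)\simeq\mathcal O(m)$. On the torus they are units $c_m\in\mathbb C[M]$, and $\Psi$ acts on the subspace above by multiplication by $c_{m'}/c_m$. The exponent set of this subspace is nonempty and lies in a translate of the pointed cone $C^\vee$. No nonzero translation maps such a set onto itself. So each $c_{m'}/c_m$ is a scalar, and we may rescale to make all $c_m$ equal. ∎

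### Proof of Theorem A

The local system and the identifications have been constructed. Part (1) follows from Lemma 5.1(a), and Lemma 5.2 applied to $\Psi_\gamma(-)\otimes\mathcal O(m)$.

For (2), extend the wall-crossing path at both ends, as in the identifications, to a path from $w^{\Sigma_-,0}$ to $w^{\Sigma_+,0}$. By Lemma 2.2, varying $\alpha$ with $\langle h,\alpha\rangle$ fixed is a homotopy of this path in $\mathcal S^{\rm nd}$.

Suppose $|\langle h,\alpha-2\pi m\rangle|<\pi\nu$. Since $\sum|h_j|=2\nu$, we can vary $\alpha$ in this way until $|\alpha_j-2\pi m_j|<\pi/2$ for all $j$. Up to homotopy, the path then passes through
$$w^{\Sigma_-,0},\quad w^{\Sigma_-,2\pi m},\quad w^{\Sigma_-,\alpha},\quad w^{\Sigma_+,\alpha},\quad w^{\Sigma_+,2\pi m},\quad w^{\Sigma_+,0}.$$

By Lemma 5.1(a,b), the first segment takes $\mathcal O(m)$ to $\mathcal P$, and the last takes $\mathcal P$ to $\mathcal O(m)$. On the three middle segments $\mathcal P$ is positive by Lemma 5.1(c). By (6), their composite takes $\mathcal P$ to $\mathcal P$. So $\Psi_\gamma\mathcal O(m)\simeq\mathcal O(m)$. The inequality on $m$ allows exactly $\nu$ consecutive values of $\langle h,m\rangle$, and Lemma 5.2 identifies $\Psi_\gamma$.

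Finally, if $\pi\nu-2\pi<\langle h,\alpha\rangle<\pi\nu$, the window is $0\le\langle h,m\rangle<\nu$. With $E$ the exceptional divisor of $\hat X$,
$$f_-^*\mathcal O(m)=f_+^*\mathcal O(m)\otimes\mathcal O(\langle h,m\rangle E).$$
For $0\le k<\nu$ we have $f_{+*}\mathcal O(kE)=\mathcal O$, because $\mathcal O(-k)$ is acyclic on the weighted projective stack $\mathbb P(|h_j|:j\in I_-)$ for $0<k<\nu$. The functor $f_{+*}f_-^*$ is an equivalence [Ka] and commutes with $\jmath^*$. By Lemma 5.2 it equals $\Psi_\gamma$. ∎

## 6. Proof of Theorem B

We attach a cycle to each transported structure sheaf. We show that its $K$-class determines the homology class of the cycle, and that this homology class determines the continued solution.

### Periods

Put $f_x=\sum x_jz^{v_j}$. For $c\in C^\circ\cap N$ put
$$\omega_c=(-1)^{\deg c-1}(\deg c-1)!\;z^cf_x^{-\deg c}\,\Omega,$$
where $\Omega$ is an invariant top form on $\mathbb T'=\mathbb T^\vee/\deg(\mathbb C^*)$. Han [H2] proves that, for a normalization of $\Omega$ depending only on $d$ and for positive real $x\in B_\Sigma$,
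$$Z_\Sigma(\mathcal O)=\mathcal I:=\Big(\int_{\mathbb R_{>0}^{d-1}}\omega_c\Big)_{c\in C^\circ\cap N}.\tag{7}$$
Write $\mathcal I^\gamma$ for the continuation of $\mathcal I$ along $\gamma$.

Let $x\in B$. Let $L$ be a compact $(d-1)$-cycle in $\{\operatorname{Re}W_x>0\}\subset T\times\Delta$, relative to $T\times\partial\Delta$. The proper map $T\times\Delta^\circ\to\mathbb T'$, $(\theta,p)\mapsto e^{y(x,p)+i\theta}$, sends $L$ to a Borel–Moore cycle in a set $\{|f_x|\ge\epsilon\sum|x_jz^{v_j}|\}$.

Take a smooth toric compactification of $\mathbb T'$ dominating the projective toric variety of $\Delta$. The closure of that set misses the hypersurface $f_x=0$. So $L$ defines a homology class of the complement of the hypersurface, relative to the toric boundary. Since $c$ is interior, $\omega_c$ extends holomorphically to that complement. As a top form it restricts to zero on the boundary divisors.

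Thus $L$ has periods $\int_L\omega_c$. They are holomorphic germs at $x$ and depend only on the relative homology class of $L$. If $x$ moves while $\operatorname{Re}W_x>0$ on $L$, the image cycles move by a proper homotopy with the same kind of lower bound on $|f_x|$. So the germs are analytic continuations of one another.

### An index formula

Fix $\Sigma'$ and put $\Lambda=\Lambda_{\Sigma'}\cap(T\times\Delta)$. This is a polyhedron of dimension $d-1$. Call a homogeneous Hamiltonian isotopy *admissible* if it preserves $T\times C$ and $T\times C^\circ$. For its final map $\phi$, write $\Phi$ for the functor given by (F3). Write $L_\phi=\phi(\{0\}\times\Delta)$, rescaled to $r=1$.

**Lemma 6.1.** *Take a top-dimensional stratum of $\Lambda$ in $T\times\Delta^\circ$. There is a small $d$-ball $D\subset T\times\Delta^\circ$ meeting $\Lambda$ once, transversally, in that stratum. There is also a sheaf $G$ with $\dot{SS}(G)\subset\mathbb R_{>0}\,\partial D$ such that*
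$$\chi\operatorname{Hom}(\Phi\mathcal P,G)=\pm\,L_\phi\cdot D$$
*for all admissible isotopies with $L_\phi\cap\partial D=\emptyset$. The complex is finite-dimensional, and the sign does not depend on the isotopy.*

*Proof.* Near a generic point of the stratum, choose affine coordinates $(\xi_0,\xi)$ on $T$, with $\xi=(\xi',\xi'')$, in which $\Lambda_{\Sigma'}$ is the conormal bundle of $\{\xi_0=0,\xi''=0\}$ near the covector $d\xi_0$. For small $\epsilon$, put
$$u_a(\xi)=|\xi|^2+a(\epsilon^2-|\xi|^2)^3,\qquad|\xi|\le\epsilon,\quad|a|\le1.$$
Let $D$ be the union of the upward conormal directions of the graphs $\xi_0=u_a(\xi)$. It meets $\Lambda$ only at $\xi=0$, $a=0$, and does so transversally. Let $G$ be the constant sheaf on $\{u_{-1}\le\xi_0<u_1\}$.

Shrinking $u_1$ to $u_{-1}$ and applying Lemma 3.1 shows that $\operatorname{Hom}(F,G)=0$ whenever $SS(F)$ misses $D$. The natural map from the skyscraper $\mathbb C_0$ to $\mathcal P$ has a cone whose microsupport misses $T\times C^\circ$, by the microlocal cut-off lemma [KS, 5.2.3]. So we may replace $\Phi\mathcal P$ by $\Phi\mathbb C_0$.

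Neither side now changes under a small perturbation of the isotopy, so we may take it real analytic. The resulting family of sheaves is then constructible, and simple along the Lagrangian swept out by $T_0^*T\setminus0$. Characteristic cycles commute with non-characteristic restriction [KS, §9.4]. So $CC(\Phi\mathbb C_0)=\phi_*[T_0^*T]$ away from the zero section.

The cycle $CC(G)$ is, up to sign, the boundary of the cone over $D$. Kashiwara's index theorem [KS, §9.5] computes $\chi\operatorname{Hom}(\Phi\mathbb C_0,G)$, up to a fixed sign, as the intersection number of the two characteristic cycles. That number is $\pm L_\phi\cdot D$. ∎

### Comparison

**Proposition 6.2.** *Let $\gamma_k$ be finitely many paths in $B$ from positive real points of large radius regions to a positive real point of $B_{\Sigma'}$. If $\sum n_k[\Psi_{\gamma_k}\mathcal O]=0$ in $K_0(X_{\Sigma'})$, then $\sum n_k\mathcal I^{\gamma_k}=0$.*

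*Proof.* Choose $D$ and $G$ for each stratum as in Lemma 6.1. Choose a small regular neighbourhood $\mathcal N$ of $\Lambda$ in $T\times\Delta$ that misses every $\partial D$. It retracts onto $\Lambda$ compatibly with $T\times\partial\Delta$. Since $\dim\Lambda=d-1$, a relative $(d-1)$-class in $\mathcal N$ is determined by its intersection numbers with the balls $D$.

Consider one path $\gamma$, extended to $w^{\Sigma',0}$. Choose $\delta$ with $3\delta<\mu$ along it. Subdivide it into pieces on which symbols differ by less than $\delta$. Start with $\mathcal P$, whose microsupport satisfies $W=r$ at the initial point.

Suppose the current sheaf satisfies $\operatorname{Re}W>2\delta r$ at the start of a piece. Then it satisfies $\operatorname{Re}W>\delta r$ throughout the piece. At the end of the piece, apply the flow of Proposition 4.1 for a finite time, until $\operatorname{Re}W>2\delta r$ again. At the final symbol $w^{\Sigma',0}$, run the flow until the microsupport lies over $\mathcal N$ from then on.

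We obtain an admissible isotopy. By (6), $\kappa_{\Sigma'}\Psi_\gamma\mathcal O$ is the limit $F_\infty$ of the last flow. The remainder of that flow stays over $\mathcal N$, and so does its translate by $c(t)$ if $t_0$ is large. The argument for Proposition 4.1(b), together with Lemma 6.1, therefore gives
$$\chi\operatorname{Hom}(\kappa_{\Sigma'}\Psi_\gamma\mathcal O,G)=\chi\operatorname{Hom}(\Phi\mathcal P,G)=\pm L_\phi\cdot D.\tag{8}$$

During this procedure the moving cycle stays in $\{\operatorname{Re}W_x>0\}$. For the last flow this holds for all positive $x$ far enough into $B_{\Sigma'}$. So the periods of $L_\phi$ are $\mathcal I^\gamma$.

By Theorem A(1), every $\mathcal O(m)$ has the form $\Psi_\gamma\mathcal O$, and these bundles generate $D^b(X_{\Sigma'})$. So $\chi\operatorname{Hom}(\kappa_{\Sigma'}(-),G)$ is finite and defines a function on $K_0$. By (8), the cycle $\sum n_kL_{\phi_k}$ has zero intersection with each $D$. It is therefore null-homologous in $\mathcal N$ relative to the boundary, and its periods vanish. ∎

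*Proof of Theorem B.* Moving $\alpha$ by $2\pi m$ multiplies the series $\Gamma_\Sigma^\circ$ by $[\mathcal O(m)]$. So it sends $Z_\Sigma(E)$ to $Z_\Sigma(E\otimes\mathcal O(-m))$. By Theorem A(1) and (7), each $\mathcal O(m)$ equals $\Psi_\rho\mathcal O$ for a large radius loop $\rho$ with $Z_\Sigma(\mathcal O(m))=\mathcal I^\rho$.

These line bundles generate $K_0$ [BH2]. So it suffices to treat $E=\Psi_\rho\mathcal O$, and we can write $[\Psi_\gamma E]=\sum n_k[\Psi_{\rho_k}\mathcal O]$ with loops $\rho_k$ in $B_{\Sigma'}$. Proposition 6.2 gives
$$\mathcal I^{\gamma\rho}=\sum n_k\mathcal I^{\rho_k}=Z_{\Sigma'}(\Psi_\gamma E).$$
This is the first assertion.

Borisov and Han [BHan] construct a constant pairing between solutions of the two systems, under which $\langle\Gamma_\Sigma,\Gamma^\circ_\Sigma\rangle$ is a universal nonzero multiple of the inverse Euler pairing. So $\langle\Gamma_\Sigma,Z_\Sigma(E)\rangle$ is that multiple of $[E]$. Continue this identity along $\gamma$, apply $\Psi_\gamma$, and compare with the same identity for $\Sigma'$. Nondegeneracy of the pairing gives the second assertion. ∎

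## 7. Proof of Theorem C

We make the local system linear over $\mathcal R=\mathrm{QCoh}([X_0/\mathbb T])$ and then change base.

Order $M$ by $u\le u'$ if $u'-u\in C^\vee$. Then $\mathcal R$ is the category of presheaves on $(M,\le)$ with Day convolution. The sheaves $\mathbb C_{V_-+2\pi u}[d]$, with their inclusion maps, multiply under convolution like this ordered group. By the cut-off lemma, $\mathbb C_{V_-}[d]$ acts as the identity on sheaves whose microsupport has $p\in C$. So $\mathcal R$ acts on such sheaves on $U\times V$, with $u$ acting as translation by $2\pi u$.

**The equivariant local system.** Put
$$\tilde{\mathcal D}(U)=\{F\in\mathrm{Sh}(U\times V):\varpi_!F\in\mathcal D(U)\}.$$
Every $G$ is naturally a retract of $\varpi^*\varpi_!G$, the sum of its translates. So $\mathrm{pr}_*\mathcal Hom(F,G)$ is a natural retract of $\mathrm{pr}_*\mathcal Hom(\varpi_!F,\varpi_!G)$. Hence Lemma 3.1 holds on $V$, with its hypotheses imposed after $\varpi_!$.

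Our flows lift to $V$, so Lemma 3.2 and Section 4 apply on $V$ as well. Thus $\tilde{\mathcal D}$ is locally constant on $B$. On small balls it is defined by the closed conditions of Proposition 4.1(a), so it is closed under colimits and translation by $2\pi M$. It is therefore a local system of $\mathcal R$-modules. The functors $R_w$ are also $\mathcal R$-linear, since $\mathcal R$ is generated by invertible objects.

**Its tropical fibres.** The functor $m\mapsto\tilde P_\Sigma(-2\pi m)$ on $(\mathbb Z^n,\le)$ is equivariant for $(M,\le)$. It extends to an $\mathcal R$-linear functor on presheaves on $\mathbb Z^n$, that is, on $\mathrm{QCoh}([\mathbb C^n/(\mathbb C^*)^n])$. After $\varpi_!$, this functor restricts to $X_\Sigma$, forgets equivariance and applies $\kappa_\Sigma$. Since $\varpi_!$ is conservative, it descends to
$$\tilde\kappa_\Sigma:\mathrm{QCoh}([X_\Sigma/\mathbb T])\to\tilde{\mathcal D}_{w^{\Sigma,0}}.$$

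On both sides, each object is a retract of the sum of its $M$-translates, and morphisms into that sum are the non-equivariant morphisms. So $\tilde\kappa_\Sigma$ is fully faithful because $\kappa_\Sigma$ is. Its image is closed under colimits and retracts and contains each $\varpi^*\kappa_\Sigma\mathcal O(m)$. So it contains every $\varpi^*\varpi_!F$, and hence every $F$.

**Its monodromy.** Section 5 computes the transport of the equivariant bundles $\mathcal O(m)$ without change. Transport fixes constant sheaves, so it commutes $\mathcal R$-linearly with $\jmath^*$.

Equivariant automorphisms of $\mathcal O(m)$ are scalars. So in Lemma 5.2 there are now unique isomorphisms $\Psi\mathcal O(m)\simeq\mathcal O(m)$ that are the identity on the torus. By uniqueness they respect morphisms and the action of $(M,\le)$. Mapping spaces between line bundles are discrete, so there are no higher coherences to check. Thus Theorem A(1,2) hold as isomorphisms of $\mathcal R$-linear functors.

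**Base change.** The stacks $[\{s=0\}/\mathbb G_m]\subset[X_0/\mathbb G_m]$ are affine over $[X_0/\mathbb T]$. They correspond to two commutative algebras in $\mathcal R$. Modules over these algebras in $\tilde{\mathcal D}$ form two local systems, related by a forgetful functor. Since $s$ is not a zero divisor on $X_\Sigma$, their fibres over $B_\Sigma$ are
$$\mathrm{QCoh}([S_\Sigma/\mathbb G_m])\longrightarrow\mathrm{QCoh}([X_\Sigma/\mathbb G_m]).$$

In the first category, the perfect complexes are the compact objects. Since $X_\Sigma$ is smooth, the bounded coherent complexes are the objects whose image in the second is compact. Both conditions are preserved by transport. The fibrewise quotient is the required local system.

**Complete intersections.** Let $Y$ be cut out by sections $s_k$ of the nef line bundles $L_k$ of a nef partition of a projective toric orbifold. The total space of $\bigoplus L_k^{-1}$ is one of the stacks $X_\Sigma$. Its vectors $v_j$ form the Cayley configuration of the partition, so the $x_j$ are the coefficients of the Batyrev–Borisov mirror.

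Let $\mathbb G_m$ scale the fibre coordinates $t_k$, and put $s=\sum t_ks_k$. Derived Knörrer periodicity [Is, Hi] gives $\mathrm{MF}(X_\Sigma,s)\simeq D^b(Y)$. This completes the proof. ∎

## References

- [BHH] M. Barbieri, A. Hanlon, J. Hicks, *Monodromy action of mirror stops for toric Calabi–Yau surfaces*, arXiv:2604.27615.
- [BHan] L. Borisov, Z. Han, *On hypergeometric duality conjecture*, Adv. Math. 442 (2024).
- [BH1] L. Borisov, R. P. Horja, *Mellin–Barnes integrals as Fourier–Mukai transforms*, Adv. Math. 207 (2006).
- [BH2] L. Borisov, R. P. Horja, *Applications of homological mirror symmetry to hypergeometric systems: duality conjectures*, Adv. Math. 271 (2015).
- [DS] W. Donovan, E. Segal, *Mixed braid group actions from deformations of surface singularities*, Comm. Math. Phys. 335 (2015).
- [FLTZ] B. Fang, C.-C. M. Liu, D. Treumann, E. Zaslow, *The coherent-constructible correspondence for toric Deligne–Mumford stacks*, IMRN (2014).
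- [Fu] W. Fulton, *Introduction to Toric Varieties*, Princeton, 1993.
- [GKZ] I. Gelfand, M. Kapranov, A. Zelevinsky, *Discriminants, Resultants, and Multidimensional Determinants*, Birkhäuser, 1994.
- [GKS] S. Guillermou, M. Kashiwara, P. Schapira, *Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems*, Duke Math. J. 161 (2012).
- [HLS] D. Halpern-Leistner, S. Sam, *Combinatorial constructions of derived equivalences*, J. Amer. Math. Soc. 33 (2020).
- [H1] Z. Han, *Analytic continuation of better-behaved GKZ systems and Fourier–Mukai transforms*, Épijournal Géom. Algébrique 9 (2025), Art. 11.
- [H2] Z. Han, *Central charges in local mirror symmetry via hypergeometric duality*, arXiv:2404.16258.
- [HHP] M. Herbst, K. Hori, D. Page, *Phases of N=2 theories in 1+1 dimensions with boundary*, arXiv:0803.2045.
- [Hi] Y. Hirano, *Derived Knörrer periodicity and Orlov's theorem for gauged Landau–Ginzburg models*, Compos. Math. 153 (2017).
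- [Is] M. U. Isik, *Equivalence of the derived category of a variety with a singularity category*, IMRN (2013).
- [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
- [Ka] Y. Kawamata, *Log crepant birational maps and derived categories*, J. Math. Sci. Univ. Tokyo 12 (2005).
- [Ki] A. Kite, *Fundamental Group Actions on Derived Categories*, PhD thesis, King's College London, 2018.
- [Kuo] C. Kuo, *Wrapped sheaves*, Adv. Math. 415 (2023).
- [Kuw] T. Kuwagaki, *The nonequivariant coherent-constructible correspondence for toric stacks*, Duke Math. J. 169 (2020).
- [NS] D. Nadler, V. Shende, *Sheaf quantization in Weinstein symplectic manifolds*, arXiv:2007.10154.
- [RS] M. Robalo, P. Schapira, *A lemma for microlocal sheaf theory in the ∞-categorical setting*, Publ. RIMS 54 (2018).
- [Se] E. Segal, *Equivalences between GIT quotients of Landau–Ginzburg B-models*, Comm. Math. Phys. 304 (2011).
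- [ST] P. Seidel, R. Thomas, *Braid group actions on derived categories of coherent sheaves*, Duke Math. J. 108 (2001).
- [SV1] Š. Špenko, M. Van den Bergh, *Perverse schobers and GKZ systems*, arXiv:2007.04924.
- [SV2] Š. Špenko, M. Van den Bergh, *HMS symmetries of toric boundary divisors*, arXiv:2403.15660.
- [St] G. W. Stewart, *On scaled projections and pseudoinverses*, Linear Algebra Appl. 112 (1989).
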